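\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\spec#1#2{\medskip\noindent\textbf{#1.} \emph{#2}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\PD}{{\rm PD}^3}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Lim}{Lim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

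\title[Residually finite Poincar\'e duality pairs]
{Residually finite Poincar\'e duality pairs in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely presented orientable $\PD$--pair of groups with non--empty toral boundary comes from a compact aspherical $3$--manifold if and only if its ambient group is residually finite. As applications we prove Wall's conjecture for finitely presented residually finite $\PD$--groups which contain $\Z^2$, and we characterize the groups of classical knots algebraically.
\end{abstract}

\maketitle

\section*{Introduction}

Poincar\'e duality complexes are meant to capture the homotopy types of manifolds. In dimension $3$ their classification is complete. Hendriks showed that the fundamental triple determines the homotopy type, Turaev described the triples which occur, and Baues and Bleile \cite{BB} extended the classification to all dimensions. These results do not say which triples belong to manifolds, and even the weaker question in Section 4 of \cite{BB}, which triples belong to finite complexes with one top cell, is open. The essential case is that of aspherical complexes, where one meets Wall's conjecture that every $\PD$--group is the fundamental group of a closed $3$--manifold, together with its version for pairs; see \cite{Wall} and \cite{PDD3}.

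The known cases require a special structure on the group. Hillman and Bowditch \cite{Bow} treated groups with an infinite cyclic normal subgroup. Groups which fibre algebraically are $3$--manifold groups \cite{PDD3}, and there are virtual fibring criteria for RFRS groups \cite{FIK}. For hyperbolic groups the conjecture follows from Cannon's conjecture, of which a proof was announced recently \cite{Cannon}. Kropholler \cite{Kro}, Dunwoody and Swenson \cite{DS} and Castel \cite{Cas} established the torus decomposition. However, its atoroidal pieces were not known to be manifolds, not even when they have the homology of a knot complement.

By Hempel \cite{Hem} and geometrization, $3$--manifold groups are residually finite. We prove that this condition is sufficient as soon as a torus is present. Call an orientable $\PD$--pair of groups \emph{toral} if its boundary is non--empty and consists of copies of $\Z^2$. The main result is

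\spec{Theorem \ref{main}}{A toral $\PD$--pair $(G,\cP)$ with $G$ finitely presented is realizable by a compact aspherical $3$--manifold if and only if $G$ is residually finite.}

\spec{Corollary \ref{closed}}{A finitely presented $\PD$--group containing $\Z^2$ is the fundamental group of a closed aspherical $3$--manifold if and only if it is residually finite.}

\spec{Corollary \ref{knots}}{A group $G$ is the group of a non--trivial knot in $S^3$ if and only if it is finitely presented and residually finite, and has a subgroup $P\cong\Z^2$, containing a normal generator of $G$, for which $(G,P)$ is an orientable $\PD$--pair.}

\medskip

We assume nothing about curvature, linearity or the group ring of $G$, and we do not use \cite{Cannon}. Closed groups without $\Z^2$ are beyond the reach of the method.

The proof approximates $G$ by quotients which retain Poincar\'e duality. Let $G_k$ be normal of finite index in $G$, and let $R_k$ be the smallest normal subgroup of $G_k$ with locally indicable quotient, as in \cite{HS}. Then ${\rm H}_1(R_k;\Q)=0$, so $G/R_k$ inherits rational duality. Any finite group acts freely on a rational homology sphere, so one cannot expect to control all of $G/R_k$. We show that the part of $G/R_k$ next to a boundary torus is a $3$--orbifold group, and that the remainder is attached along finite groups which are abelian or lie in ${\rm O}(3)$. If $G$ is atoroidal, the theory of $\mathbb R$--trees then rules out the remainder as $k\to\infty$.

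This requires a realization theorem for locally indicable groups which satisfy duality only over $\Q$. It is proved in Section \ref{LI}. The homological arguments in Section \ref{holes} adapt the coarse Alexander duality of Kapovich and Kleiner \cite{KK} and the coherence argument of Jaikin-Zapirain and Linton \cite{JLi}. Section \ref{walls} uses cross--connected components, as in \cite{DS}. The analytic input is deferred to Sections \ref{unif} and \ref{cc}. There we uniformize boundary surfaces by a version of the classical area method, and we exclude degenerate Kleinian groups by means of the finite rank commutators familiar from \cite{Lin}.

\section{Poincar\'e duality groups and pairs}\label{prelim}

We use $\PD$--pairs of groups $(G,\cP)$, with $\cP=\{P_i\}$, in the sense of Bieri and Eckmann \cite{BE}. Such a pair is \emph{realizable} if $G=\pi_1N$ for a compact aspherical $3$--manifold $N$ whose boundary subgroups are the $P_i$, up to conjugacy. It is \emph{atoroidal} if every subgroup $\Z^2$ of $G$ is conjugate into some $P_i$. A \emph{surface group} is the fundamental group of a closed orientable surface of positive genus.

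The \emph{double} $DA$ of a group $A$ along a family of subgroups is the fundamental group of the graph of groups with two vertices $A$ and one edge for each member of the family. The double of an orientable $\PD$--pair is an orientable $\PD$--group. The retraction $DA\to A$ has free kernel, so $DA$ is locally indicable if $A$ is.

A \emph{rational $\PD$--group} is a torsion free group $\Gamma$ of type ${\rm FP}$ over $\Q$ such that ${\rm H}^*(\Gamma;\Q\Gamma)$ is the trivial module $\Q$, concentrated in degree $3$. Then ${\rm H}^k(\Gamma;M)\cong{\rm H}_{3-k}(\Gamma;M)$ for all $\Q\Gamma$--modules $M$, the group $\Gamma$ has one end, and its subgroups of infinite index have ${\rm cd}_\Q\le2$ \cite{Str}. From now on, type ${\rm FP}$ refers to $\Q$.

We quote two theorems. The first is the torus decomposition, see \cite{Kro}, \cite{Cas}, \cite{Bow}, \cite{Wall} and \cite{PDD3}.

\begin{theorem}\label{jsj}
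An orientable $\PD$--group or a toral $\PD$--pair is a finite graph of groups with edge groups $\Z^2$ and elliptic boundary subgroups, with the following properties. Each vertex group forms a $\PD$--pair with its incident edge groups and boundary subgroups. This pair is either realizable by a Seifert manifold, or it is atoroidal and its group has no non--trivial abelian normal subgroup.
\end{theorem}

The second combines geometrization with Mostow rigidity and Nielsen realization, see \cite{Zim}, \cite{MS} and \cite{KL}.

\begin{theorem}\label{virt}
Suppose that $E$ contains the fundamental group of a closed aspherical $3$--manifold with finite index and has no non--trivial finite normal subgroup. Then $E$ is the fundamental group of a closed $3$--orbifold covered by $\mathbb R^3$, and its finite subgroups embed in ${\rm O}(3)$. If $E$ is torsion free, the orbifold is a manifold.
\end{theorem}

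Let $\cU(A)$ be the algebra of operators affiliated with the von Neumann algebra $\mathcal N(A)$, and let $\cD(A)$ be the division closure of $\Q A$ in $\cU(A)$. Suppose that $A$ is locally indicable. Then $\cD(A)$ is a division ring \cite{JL}, and dimensions over it agree with von Neumann dimensions \cite{Luck}. If $A=N\rtimes\langle t\rangle$, then $\cD(A)$ is the Ore field of the skew Laurent polynomial ring $\cD(N)[t^{\pm1}]$. Thus each element has a Laurent expansion with \emph{components} in the $\cD(N)t^n$. These expansions are compatible with passage to subgroups.

\begin{lemma}\label{comm}
Let $A$ be finitely generated, locally indicable and not cyclic. If $A$ commensurates an infinite cyclic subgroup $\langle c\rangle$, then ${\rm H}^1(A;\cD(A))=0$ and $A$ has one end.
\end{lemma}

\begin{proof}
As $c-1$ is invertible, each class contains a cocycle $b$ with $b(c)=0$. A relation $c^mg=gc^n$ gives $(c^m-1)b(g)=0$, so $b=0$. In particular $A$ is not a free product, and Stallings' theorem applies.
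\end{proof}

\section{Residually finite pairs}\label{RF}

\begin{theorem}\label{main}
A toral $\PD$--pair $(G,\cP)$ with $G$ finitely presented is realizable by a compact aspherical $3$--manifold if and only if $G$ is residually finite.
\end{theorem}

\begin{corollary}\label{closed}
A finitely presented $\PD$--group containing $\Z^2$ is the fundamental group of a closed aspherical $3$--manifold if and only if it is residually finite.
\end{corollary}

\begin{proof}
By Theorem \ref{virt} we may assume that the group is orientable. If the decomposition in Theorem \ref{jsj} has no edges, the group is that of a Seifert manifold. Otherwise we realize the vertex pairs by Theorem \ref{main} and glue them along tori.
\end{proof}

\begin{corollary}\label{knots}
A group $G$ is the group of a non--trivial knot in $S^3$ if and only if it is finitely presented and residually finite, and has a subgroup $P\cong\Z^2$, containing a normal generator of $G$, for which $(G,P)$ is an orientable $\PD$--pair.
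\end{corollary}

\begin{proof}
The conditions are necessary. Conversely, let $N$ realize $(G,P)$. The normal generator generates the infinite group ${\rm H}_1(N;\Z)$, so it is primitive in $P$. Dehn filling along it gives a simply connected closed manifold, which is $S^3$.
\end{proof}

Theorem \ref{main} is a consequence of the next proposition, which we prove in Section \ref{limit}.

\begin{proposition}\label{atoroidal}
Let $(G,\cP)$ be an atoroidal toral $\PD$--pair. Suppose that $G$ is finitely presented and residually finite and has no non--trivial abelian normal subgroup. Then $G$ is isomorphic to a discrete subgroup of $\Isom\HH^3$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity follows from \cite{Hem}. The vertex groups in Theorem \ref{jsj} are finitely presented and residually finite, so it suffices to realize a pair as in Proposition \ref{atoroidal}. A compact core $N$ of $\HH^3/G$ is aspherical, and its boundary is incompressible since $G$ has one end. So $N$ gives a second structure of a $\PD$--pair on $G$. An atoroidal pair with $\chi(G)=0$ is determined by its ambient group \cite[Lemma 9]{Hil}. Hence $N$ realizes $(G,\cP)$.
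\end{proof}

\section{The holes of a subgroup}\label{holes}

In this section and the next, $\Gamma$ is a rational $\PD$--group with a fixed Cayley graph, on which it acts from the left. We write $N_r(Z)$ for the $r$--neighbourhood of $Z\subset\Gamma$, and call a set \emph{$Z$--bounded} if it lies in some $N_r(Z)$. The coboundary $\delta f$ of a function $f$ on $\Gamma$ is a function on oriented edges.

Let $A\le\Gamma$ be finitely generated and of infinite index. The components of $\Gamma\setminus N_r(A)$ form finitely many $A$--orbits, and the stabilizer of each acts cofinitely on its frontier. Let $\cH_r$ be the set of components which are not $A$--bounded, and let $\Delta_r$ be the kernel of the augmentation $\Q[\cH_r]\to\Q$. The natural maps $\cH_{r+1}\to\cH_r$ are surjective.

\begin{lemma}\label{functions}
For any subgroup $A$ and any $\Q A$--module $M$, the group ${\rm H}_2(A;M)$ consists of the functions $f:\Gamma\to M$ for which $\delta f$ is $A$--equivariant with $A$--bounded support, modulo constants and equivariant functions with $A$--bounded support. Corestriction is given by summing the translates of $\delta f$. If $A$ is finitely generated and of infinite index, then $f$ represents zero if and only if it is constant outside an $A$--bounded set, and
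\[{\rm H}_2(A;M)=\bigcup_r\Hom_A(\Delta_r,M).\]
\end{lemma}

\begin{proof}
The first two statements spell out the isomorphism ${\rm H}_2(A;M)\cong{\rm H}^1(\Gamma;\Ind_A^\Gamma M)$. Such a function satisfies $f(ax)=af(x)+b(a)$ for a cocycle $b$ of $A$. If $f=m$ outside an $A$--bounded set, then $f-m$ is equivariant, which proves the criterion. For large $r$ the function $f$ is constant on each member of $\cH_r$, and so defines an element of $\Hom_A(\Delta_r,M)$. Conversely, such an element determines $f$ on the members of $\cH_r$ up to a constant, and hence determines $b$. We extend $f$ over the rest of the free $A$--set $\Gamma$ by the same formula.
\end{proof}

\begin{lemma}\label{coherent}
If $\Gamma$ is locally indicable, every finitely generated subgroup $A$ is of type ${\rm FP}$.
\end{lemma}

\begin{proof}
We may assume that $A$ is non--trivial and of infinite index. Put $\cD=\cD(A)$. As $\Gamma$ has one end, the members of $\cH_r$ have infinite frontiers and hence non--trivial stabilizers. So $\Hom_A(\Q[\cH_r],\cD)=0$, and $\Hom_A(\Delta_r,\cD)$ embeds in ${\rm H}^1(A;\cD)$. By Lemma \ref{functions}, ${\rm H}_2(A;\cD)$ is finite dimensional.

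There is a projective resolution $0\to P\to\Q A^d\to\Q A\to\Q\to0$, and we have shown that $\cD\otimes P$ is finite dimensional. Write $P$ as a summand of a free module. Finitely many elements of $P$ span $\cD\otimes P$. They involve only finitely many basis elements, and hence so does all of $P$.
\end{proof}

\begin{proposition}\label{pair}
Let $A\le\Gamma$ be one--ended, of type ${\rm FP}$ and of infinite index. Then the sets $\cH_r$ stabilize to an $A$--set $\cH=\cH(A)$ with at least two elements, the \emph{holes} of $A$. Let $U_1,\dots,U_m$ represent the orbits, let $S_j$ be the stabilizer of $U_j$, and let $z_j\in{\rm H}_2(S_j;\Q)$ be the class of the indicator function of $U_j$.
\begin{enumerate}
\item Each $S_j$ is a surface group and $z_j\ne0$. Up to scalars, the only relation among the $z_j$ in ${\rm H}_2(A;\Q)$ is $\sum z_j=0$.
\item For every $\Q A$--module $M$ there is an exact sequence, with coefficients in $M$,
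\begin{multline}\label{les}
0\to{\rm H}^0(A)\to\textstyle\bigoplus{\rm H}^0(S_j)\to{\rm H}_2(A)\to{\rm H}^1(A)\to\bigoplus{\rm H}^1(S_j)\\
\to{\rm H}_1(A)\to{\rm H}^2(A)\to\textstyle\bigoplus{\rm H}^2(S_j)\to{\rm H}_0(A)\to0.
\end{multline}
\item For $M=\Q$, and for $M=\cD(A)$ if $A$ is locally indicable, the image of ${\rm H}^1(A;M)$ has half the dimension of $\bigoplus{\rm H}^1(S_j;M)$.
\item A surface subgroup has exactly two holes and preserves both. If two distinct holes of $A$ have commensurable stabilizers, these have finite index in $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $A$ is a rational duality group of dimension $2$. With $D={\rm H}^2(A;\Q A)\ne0$ we have $\Ext^k_A(D,M)={\rm H}_{2-k}(A;M)$. The identity of $D$ lies in some $\Hom_A(\Delta_r,D)$. By naturality $\Hom_A(\Delta_s,-)=\Hom_A(D,-)$ for $s\ge r$, so $\Delta_s\cong D$. This proves stabilization. Applying $\Ext_A^*(-,M)$ to $0\to D\to\Q[\cH]\to\Q\to0$ gives (2). The second map in (\ref{les}) sends $x\in M^{S_j}$ to the corestriction of $z_j\otimes x$, which gives the statement on relations. Neither $U_j$ nor its complement is $S_j$--bounded, so $z_j\ne0$.

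The module $\Q[\cH]$ is of type ${\rm FP}$, and hence so is each $S_j$. For $M=\Q A$, the sequence (\ref{les}) shows that $S_j$ has one end and that
\[0\to D\to\textstyle\bigoplus_j\Ind_{S_j}^AD_j\to\Q\to0\]
is exact, where $D_j={\rm H}^2(S_j;\Q S_j)$. The classes $z_j\in\Hom_{S_j}(D_j,\Q)$ define a surjection of the middle term onto $\Q[\cH]$. Its restriction to $D$ is the inclusion, by the description of the second map in (\ref{les}). Since $D$ has codimension one on both sides, the surjection is bijective. Thus $D_j$ is the trivial module $\Q$. By Bowditch \cite{Bow}, a group $S$ of type ${\rm FP}_2$ over $\Q$ with $\dim{\rm H}^2(S;\Q S)=1$ is virtually a surface group. As $S_j$ is torsion free, (1) follows.

For (3), count dimensions in (\ref{les}), using $\dim{\rm H}^k(A)=\dim{\rm H}_k(A)$. If $A$ is a surface group, then $D=\Q$, which proves the first part of (4). For the second, let $S$ be the intersection of the two stabilizers. The given holes account for both holes of $S$, so their complement, which contains $A$, is $S$--bounded.
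\end{proof}

We call $A$ \emph{geometric} if the pair $(A,\{S_j\})$ is realizable, and we write $DA$ for the double along the $S_j$.

\begin{remark}\label{core}
If $\Gamma=\pi_1M$ for a closed aspherical $3$--manifold $M$, then $A$ is geometric. Indeed, the cover with group $A$ has a compact aspherical core $N$ with incompressible boundary \cite{Scott}, and the holes correspond to the components of $\widetilde M\setminus\widetilde N$.
\end{remark}

\begin{lemma}\label{double}
For $A$ as in Proposition \ref{pair}, $DA$ is a rational $\PD$--group.
\end{lemma}

\begin{proof}
The double is torsion free and of type ${\rm FP}$. Let $\mathcal E$ be the set of edges of its Bass--Serre tree, and let $\Delta_v\subset\Q[\mathcal E]$ consist of the combinations of edges at the vertex $v$ with coefficient sum zero. By the preceding proof and the Mayer--Vietoris sequence, ${\rm H}^*(DA;\Q[DA])$ consists of the kernel of $\bigoplus_v\Delta_v\to\Q[\mathcal E]$ in degree $2$ and its cokernel in degree $3$. The kernel vanishes, as one sees at an extremal vertex of the support of an element. The cokernel is $\Q$.
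\end{proof}

\begin{lemma}\label{vertex}
Let $\Gamma$ act minimally on a non--trivial tree with surface groups as edge stabilizers. Then the stabilizer $H$ of a vertex $v$ is one--ended, of type ${\rm FP}$ and of infinite index, and $\cH(H)$ is the $H$--set of edges at $v$.
\end{lemma}

\begin{proof}
Type ${\rm FP}$ passes from $\Gamma$ and the edge groups to $H$. The edge groups would be elliptic in a free splitting of $H$, which would therefore extend to $\Gamma$. For an edge $e$ at $v$ let $E_e$ be the set of $g$ for which $gv$ lies beyond $e$. These sets partition $\Gamma\setminus H$. The frontier of $E_e$ and the sets $E_e\cap N_r(H)$ are bounded with respect to the stabilizer of $e$. By Proposition \ref{pair}(4), each $E_e$ contains exactly one hole of $H$.
\end{proof}

\section{Walls}\label{walls}

A \emph{wall} is a coset $W=gS$ of a surface subgroup $S\le\Gamma$. Fix a hole $U$ of $S$. The \emph{sides} of $W$ are $E=gU$ and its complement $E^c$. A set $Z$ \emph{lies on the side} $E$ if it is $E$--bounded, and $W$ \emph{separates} $Z$ if $Z$ lies on neither side. Two walls \emph{cross} if one separates the other. Walls with commensurable stabilizers are at finite Hausdorff distance, and they separate the same sets.

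\begin{lemma}\label{basic}
\begin{enumerate}
\item If $W$ separates a finitely generated one--ended subgroup $H$, then $H$ meets the stabilizer of $W$ in an infinite group.
\item If $W$ separates the wall $W'$, then $W'$ separates $W$. Walls lying on opposite sides of a third wall do not cross.
\item Among the walls in finitely many $\Gamma$--orbits, crossing walls come within a uniform distance of each other. Moreover, there is a $t$ such that, whenever $W'$ does not cross $W$, we have $W'\subset N_t(E)$ for a side $E$ of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The frontier of $E\cap H$ in $H$ is bounded with respect to the intersection of $H$ with the stabilizer of $W$. This gives (1).

Suppose that $W'$ lies on the side $E$ of $W$. For large $r$, the set $E^c\setminus N_r(W)$ misses the frontier of the sides of $W'$. By Proposition \ref{pair}(4) it has just one component which is not $W$--bounded, and this is at finite Hausdorff distance from $E^c$. So $E^c$ lies on one side of $W'$, and so does every set lying on the side $E^c$, including $W$. This gives (2).

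A wall is connected after thickening by a uniform amount. So a wall far from $W$ is contained in a side of $W$. The remaining pairs form finitely many $\Gamma$--orbits, which gives (3).
\end{proof}

The proof of (2) shows that, if $W$ and $W'$ do not cross, then one of the four intersections of their sides is $W$--bounded. Hence the theorems of Scott and Swarup on almost invariant sets with intersection number zero \cite[Theorems 2.5 and 2.8]{SS} take the following form.

\begin{theorem}\label{tree}
Suppose that no two walls cross in a non--empty finite union of $\Gamma$--orbits of walls. Then $\Gamma$ acts minimally on a tree with surface groups as edge stabilizers, such that the stabilizers of the edges and of the given walls form the same commensurability classes. We may take one orbit of edges for each conjugacy class of these commensurability classes.
\end{theorem}

The next lemma produces such walls. Let $L\le\Gamma$, and let $\cW$ be the family of left cosets in $L$ of finitely many surface subgroups of $L$. Let $\cC$ be a component of the graph whose vertices are the members of $\cW$ and whose edges are the crossings, and let $A_\cC$ be its stabilizer in $L$. By Lemma \ref{basic}(3), $A_\cC$ acts cofinitely on $\cC$. So it is finitely generated and at finite Hausdorff distance from $\bigcup\cC$. It has one end, since in a free splitting the stabilizers of crossing walls would fix the same vertex, by Lemma \ref{basic}(1). A \emph{boundary wall} of a subgroup $A$ is a coset $aS_j$ with $a\in A$.

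\begin{lemma}\label{tower}
Suppose that every $A_\cC$ is of type ${\rm FP}$ and of infinite index in $\Gamma$.
\begin{enumerate}
\item If a wall $W$ crosses no member of $\cC$, then $A_\cC\subset N_t(E)$ for a side $E$ of $W$. Here $t$ depends only on $\cC$ and the $\Gamma$--orbit of $W$.
\item No two boundary walls of the groups $A_\cC$ cross.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A member of $\cC$ which lies on both sides of $W$ has stabilizer commensurable with that of $W$. It then crosses no member, and is the only one. Otherwise all members lie on the same side, by Lemma \ref{basic}(2) and connectedness. In both cases Lemma \ref{basic}(3) applies.

(2) A boundary wall $W$ of $A_\cC$ does not separate $A_\cC$, so it crosses no member of $\cC$. By (1), the other members of $\cW$ do not separate $A_\cC\supset W$. Thus $W$ crosses no member of $\cW$. By (1) again, it separates no $A_{\cC'}$.
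\end{proof}

\begin{lemma}\label{product}
Let $Y=F_2\times\langle c\rangle$ be a subgroup of $\Gamma$, where $F_2$ is free of rank two.
\begin{enumerate}
\item Some subgroup $T=\langle x,c\rangle\cong\Z^2$ with $x\in F_2$ separates $Y$.
\item The stabilizer of a wall which separates $Y$ contains a non--trivial power of $c$, provided it is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
If $T$ does not separate $Y$, it stabilizes a hole of $Y$. There are finitely many orbits of holes and infinitely many conjugacy classes of maximal abelian subgroups $\langle x,c\rangle$. This gives (1).

For (2), let $J$ be the intersection of the stabilizer with $Y$, and suppose $J\cap\langle c\rangle=1$. The frontier in $Y$ of a side lies in some $N_r(J)$. Each line $y\langle c\rangle$ meets $N_r(J)$ in a set of uniformly bounded diameter, and some line misses it, as $J$ is cyclic. Adjacent lines are parallel, so all ends of all lines are in the same side $E$. Hence $Y\cap E^c$ is $J$--bounded, a contradiction.
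\end{proof}

\section{Locally indicable groups}\label{LI}

Throughout this section $\Gamma$ is a locally indicable rational $\PD$--group. We use Lemma \ref{coherent} without mention. The aim is

\begin{theorem}\label{li}
If $\Gamma$ splits non--trivially over $\Z^2$, it is the fundamental group of a closed aspherical $3$--manifold.
\end{theorem}

The proof uses the following result, to which Sections \ref{unif} and \ref{cc} are devoted.

\begin{theorem}\label{klein}
A finitely generated one--ended subgroup $A\le\Gamma$ of infinite index is geometric if it does not contain $\Z^2$.
\end{theorem}

\begin{lemma}\label{kernel}
If $\varphi:\Gamma\to\Z$ is surjective and its kernel $K$ does not contain $\Z^2$, then $\Gamma$ is virtually the fundamental group of a closed aspherical $3$--manifold.
\end{lemma}

\begin{proof}
The indicator function of $\{\varphi>0\}$ defines a class $z\in{\rm H}_2(K;\Q)$, which comes from a finitely generated subgroup. The one--ended free factors of this subgroup are geometric. Hence $z$ is a rational combination of classes of finitely many surface subgroups of $K$. Let $\cW$ be the family of their cosets in $K$. Then $z$ is represented by a function $f$ with
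\[\delta f=\sum_{W\in\cW}q_W\,\delta1_{E_W},\]
where the numbers $q_W$ and the sides $E_W$ are chosen $K$--equivariantly. By Lemma \ref{functions}, $f$ is $K$--invariant.

For a component $\cC$, put $A=A_\cC$ and let $\delta f_\cC$ be the sum of the terms with $W\in\cC$. For $W\notin\cC$ choose a side as in Lemma \ref{tower}(1), $A$--equivariantly, and let $\epsilon_W$ be the value of $1_{E_W}$ on it. On $A$ the sum $\sum_{W\notin\cC}q_W(1_{E_W}-\epsilon_W)$ is pointwise finite and $A$--invariant, and it differs from $f-f_\cC$ by a constant. So $f_\cC$ is $A$--invariant, and its class in ${\rm H}_2(A;\Q)$ is a combination of the classes $z_j$ of the holes of $A$. Consequently $z$ is a combination of the classes of the boundary walls of the groups $A_\cC$.

The $K$--translates of these walls, for representatives $\cC$ of the finitely many orbits, do not cross, by Lemma \ref{tower}(2). By Lemma \ref{basic}(3) the same is true for the translates under $\Gamma'=\varphi^{-1}(n\Z)$ if $n$ is large. Theorem \ref{tree} gives a $\Gamma'$--tree. In ${\rm H}_2(\Gamma';\Q)\cong{\rm H}^1(\Gamma';\Q)$ the class of each wall is a multiple of the homomorphism which counts signed crossings of an orbit of edges. So it vanishes on vertex groups. The image of $z$ is a non--zero multiple of $\varphi$, so the vertex groups lie in $K$. By Lemma \ref{vertex} and Theorem \ref{klein}, they are realized by compact aspherical manifolds whose boundary subgroups are the incident edge groups. Gluing these realizes $\Gamma'$.
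\end{proof}

\begin{lemma}\label{seifert}
Let $A\le\Gamma$ be finitely generated, not cyclic and of infinite index, and suppose that it commensurates an infinite cyclic subgroup $\langle c\rangle$. Then $DA$ is virtually the group of a closed aspherical Seifert manifold, and $A$ is virtually the product of a free group with $\Z$.
\end{lemma}

\begin{proof}
By Lemma \ref{comm} and Proposition \ref{pair}(3), $A$ has one end and each $S_j$ is $\Z^2$. First suppose that a power of $c$ generates a normal subgroup. Each $S_j$ meets it non--trivially, as $A$ does not contain $\Z^3$. So a further power generates a normal subgroup $C$ of $DA$. The quotient $Q=DA/C$ is of type ${\rm FP}_2$, and ${\rm H}^2(Q;\Q Q)\cong{\rm H}^3(DA;\Q[DA])=\Q$. By \cite{Bow}, $Q$ is virtually a surface group. Its subgroup $A/C$ of infinite index is virtually free, and both assertions follow.

It remains to exclude a relation $gc^mg^{-1}=c^n$ with $\mu=n/m\ne\pm1$. Let $Y=\langle c,g\rangle$ and let $K$ be the normal closure of $c$ in $Y$, so $Y/K\cong\Z$. Finitely many conjugates $g^icg^{-i}$ generate a group in which a power of $c$ is central. By the first case and transfer, $c$ is a basis of its first rational homology. So ${\rm H}_1(K;\Q)=\Q$, and $g$ acts on it by $\mu$.

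Let $\Q_\nu$ be the module on which $K$ acts trivially and $g$ acts by $\nu$. The groups ${\rm H}_1(Y;\Q_\nu)$ for $\nu=\mu^{\pm1}$ have dimensions $0$ and $1$, in some order. As ${\rm H}^1(Y;\Q)=\Q$, Proposition \ref{pair}(3) shows that $Y$ has one orbit of holes, and that its stabilizer does not lie in $K$. This stabilizer is therefore acyclic with coefficients in $\Q_\nu$, and (\ref{les}) gives
\[{\rm H}_2(Y;\Q_\nu)\cong{\rm H}^1(Y;\Q_\nu)\cong{\rm H}_1(Y;\Q_{1/\nu})^*.\]
So the Euler characteristics of $Y$ with coefficients in $\Q_\mu$ and $\Q_{1/\mu}$ are $1$ and $-1$. But they are equal, as both come from one finite projective complex over $\Q[Y/K]$.
\end{proof}

\begin{lemma}\label{access}
There is a bound on the number of orbits of edges in the trees of Theorem \ref{tree} whose edge groups are $\Z^2$.
\end{lemma}

\begin{proof}
Choose a closed oriented irreducible $3$--manifold $M$ and a map $M\to K(\Gamma,1)$ which is non--zero on ${\rm H}_3(-;\Q)$. Given a tree, regard $K(\Gamma,1)$ as a graph of spaces, and make the preimages of the edge tori incompressible. By the Mayer--Vietoris sequence, some preimage has non--zero total degree over its torus. By Lemma \ref{vertex} and the statement on relations in Proposition \ref{pair}(1), all of them do.

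By Haken's finiteness theorem, all but a bounded number of vertex spaces are covered only by product regions. The group of such a region fixes two edges at a vertex $v$ of the tree, one for each end. If these edges coincide, the degrees of the two ends cancel. So there are two distinct edges at $v$ with commensurable stabilizers, and $v$ has valence two by Proposition \ref{pair}(4). The two edges lie in one orbit. Thus either the quotient graph is a single loop, or $v$ gives a leaf whose edge group has index two. The number of such leaves and the first Betti number of the graph are at most $\dim{\rm H}^1(\Gamma;\mathbb F_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{li}]
Take a tree as in Lemma \ref{access} with the largest number of orbits of edges, and let $H$ be the stabilizer of a vertex $v$. It suffices to show that $H$ is geometric. For this it is enough that $DH$ be virtually the group of a closed aspherical $3$--manifold, by Theorem \ref{virt}, Lemma \ref{vertex} and Remark \ref{core}. This is clear if $H$ is virtually $\Z^2$, so assume that it is not.

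Let $T\cong\Z^2$ be a subgroup of $H$. It crosses no edge wall. If it crosses $gT$, then $g\in H$, since otherwise an edge wall would lie between them. If it crosses no translate, then maximality and Theorem \ref{tree} show that $T$ is commensurable with the stabilizer of an edge, and hence with that of an edge at $v$.

Suppose that $H$ contains $Y=F_2\times\langle c\rangle$. Take $T$ as in Lemma \ref{product}(1). It separates $H$, so it is not commensurable with an edge group, and it crosses a translate. Let $A\le H$ be the stabilizer of its component in the family $\Gamma/T$. Then $A$ is not virtually $\Z^2$, and it is generated by $T$ and the $g$ for which $gT$ crosses $T$. For such $g$, Lemma \ref{product}(2) applied to $Y$ and $gYg^{-1}$ shows that the cyclic group $T\cap gTg^{-1}$ contains powers of both $c$ and $gcg^{-1}$. So $A$ commensurates $\langle c\rangle$, and its holes have stabilizers $\Z^2$.

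By Lemma \ref{tower}(2), a boundary wall of $A$ crosses no translate, so it is at finite Hausdorff distance from an edge wall. Then $H$ lies on one side of it, necessarily the side on which $A$ lies. So $H$ meets the holes of $A$ in an $A$--bounded set, and $A$ has finite index in $H$. Lemma \ref{seifert} completes this case.

Now suppose that $H$ does not contain $F_2\times\Z$. By Lemma \ref{seifert}, two subgroups $\Z^2$ of $H$ which meet non--trivially are commensurable. Hence none of them crosses a translate, so each is commensurable with an edge group. Moreover, the stabilizers of distinct edges at $v$ meet trivially. In the Bass--Serre tree of $DH$, segments of length two therefore have trivial stabilizer. So every subgroup $\Z^2$ of $DH$ is elliptic, and is commensurable with a conjugate of some $S_j$.

The image of ${\rm H}^1(H;\Q)$ in $\bigoplus{\rm H}^1(S_j;\Q)$ is Lagrangian, by Proposition \ref{pair}(1) and (3). It thus projects non--trivially to each summand, and some epimorphism $H\to\Z$ is non--zero on every $S_j$. Compose it with the retraction $DH\to H$. The kernel does not contain $\Z^2$, and Lemmata \ref{double} and \ref{kernel} apply.
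\end{proof}

\section{Quotients of a toral pair}\label{quot}

A group is \emph{small} if it is virtually $\Z^n$ with $n\le2$, and each of its finite subgroups is abelian or embeds in ${\rm O}(3)$. A small group has a solvable subgroup whose index and derived length are universally bounded. Indeed, the centralizer of a normal subgroup $\Z^n$ of finite index has index at most $12$. Its commutator subgroup is finite, and hence metabelian or of order at most $120$.

Let $(G,\cP)$ be a toral $\PD$--pair, with fixed generators for each $P_i$, and let $G_0$ be normal of finite index in $G$. Let $R$ be the intersection of the normal subgroups of $G_0$ with locally indicable quotient, and put
\[\Lambda=G/R,\qquad\Lambda_0=G_0/R.\]
Local indicability is preserved by products, subgroups and extensions. Hence $\Lambda_0$ is locally indicable and ${\rm H}_1(R;\Q)=0$.

\begin{proposition}\label{trichotomy}
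One of the following holds.
\begin{enumerate}
\item $\Lambda$ is small.
\item $\Lambda$ acts on a simplicial tree with small edge stabilizers and no global fixed point, and each $P_i$ fixes a vertex.
\item $\Lambda$ maps with small kernel onto a discrete subgroup of $\Isom\HH^3$, and the generators of the $P_i$ have translation length at most $1$.
\end{enumerate}
\end{proposition}

For the proof we need the following lemma, which is modelled on Turaev's splitting theorem.

\begin{lemma}\label{factor}
Let $\Gamma*\Gamma'$ be the quotient of an orientable $\PD$--group by a normal subgroup with trivial first rational homology. If $\Gamma$ is torsion free and one--ended, it is a rational $\PD$--group.
\end{lemma}

\begin{proof}
There is a finite projective complex $C$ over $\Q[\Gamma*\Gamma']$ with ${\rm H}_0C=\Q$, ${\rm H}_1C=0$ and $C^{3-*}\simeq C$. So the augmentation ideal is finitely presented, and it is stably isomorphic to the cokernel of $C_2\to C_1$. By duality it is stably isomorphic to its transpose, the cokernel of $C^1\to C^2$. It is also the sum of the modules induced from the augmentation ideals of $\Gamma$ and $\Gamma'$. Extend scalars along the retraction which kills $\Gamma'$. The second summand and its transpose become free. Hence the augmentation ideal $I$ of $\Q\Gamma$ is stably isomorphic to its transpose $I^t$.

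Let $F_2\to F_1\to F_0$ begin a finitely generated free resolution of $\Q$ over $\Q\Gamma$. As $\Gamma$ has one end, $0\to F^0\to F^1\to F^2\to I^t\to0$ is exact. So $\Gamma$ is of type ${\rm FP}$ and of dimension at most $3$, and ${\rm H}^{k+1}(\Gamma;\Q\Gamma)\cong\Ext^k(I^t,\Q\Gamma)={\rm H}_{2-k}(F)$ for $k=1,2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trichotomy}]
Let $\bar P_i$ be the image of $P_i$ in $\Lambda$. We have ${\rm H}^2(G,\cP;\Q\Lambda)\cong{\rm H}_1(R;\Q)=0$ and ${\rm H}^1(G;\Q\Lambda)={\rm H}^1(\Lambda;\Q\Lambda)$. So the composite
\begin{equation}\label{onto}
{\rm H}^1(\Lambda;\Q\Lambda)\to\textstyle\bigoplus{\rm H}^1(\bar P_i;\Q\Lambda)\hookrightarrow\bigoplus{\rm H}^1(P_i;\Q\Lambda)
\end{equation}
is surjective. In particular each $\bar P_i$ is infinite.

The finite subgroups of $\Lambda$ have bounded order. By Linnell's accessibility theorem \cite[Section 3.3]{GL}, there is a minimal $\Lambda$--tree with finite edge groups in which the $\bar P_i$ are elliptic, such that no vertex group splits over a finite group relative to the conjugates of the $\bar P_i$ which it contains. Number the $P_i$ so that $\bar P_1$ has least rank, and let $V$ be the vertex group containing $\bar P_1$. The cosets $g\bar P_i$ with $g\bar P_ig^{-1}\le V$ form finitely many $V$--orbits and define a peripheral family of $V$. By the relative form of Stallings' theorem \cite{Swa}, the restriction of ${\rm H}^1(V;\Q V)$ to this family is injective. By Shapiro's lemma the same holds for $V_0=V\cap\Lambda_0$.

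\emph{Case 1: $\bar P_1$ has rank one.} By (\ref{onto}) there is a function $f$ on $\Lambda$, with $\delta f$ finitely supported, which has different values at the two ends of $\bar P_1$ and is almost constant on every other coset $g\bar P_i$. Restrict $f$ to $V$, and let $t\in\bar P_1$ have infinite order. The function $f(tx)-f(x)$ is almost constant along all peripheral cosets, and almost zero on $\bar P_1$. By injectivity it has finite support. So $f$ is constant on all but finitely many orbits $\langle t\rangle x$ in $V$. But every orbit is at finite Hausdorff distance from $\langle t\rangle$, so $f$ is constant on none. Hence $V$ has two ends. Any other peripheral coset of $V$ would approach both ends, which the choice of $f$ forbids. Thus $V=\bar P_1$, which is abelian and small.

\emph{Case 2: every $\bar P_i$ has rank two.} Then the $P_i$ inject. The kernel of $DG_0\to D\Lambda_0$ is a free product of conjugates of copies of $R$, so its first rational homology vanishes. The group $\Lambda_0$ acts on the tree with trivial edge groups and elliptic peripheral subgroups. Hence $DV_0$ is a free factor of $D\Lambda_0$.

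In a free splitting of $DV_0$ the peripheral subgroups would be elliptic. So the conjugates of both copies of $V_0$ would be elliptic, and adjacent ones would fix the same vertex. Thus $DV_0$ has one end. By Lemma \ref{factor} it is a rational $\PD$--group. It is locally indicable, and its splitting as a double is non--trivial, since $DV_0\ne\Z^2$. Theorem \ref{li} gives $DV_0=\pi_1M$ for a closed aspherical $3$--manifold $M$.

The group $DV_0$ is normal of finite index in $DV$. A finite normal subgroup of $DV$ acts trivially on the Bass--Serre tree, so it lies in $\Z^2$ and is trivial. By Theorem \ref{virt}, the finite subgroups of $DV$ embed in ${\rm O}(3)$.

In both cases the finite subgroups of $V$ are small. If $V\ne\Lambda$, collapse all edges which are not incident with the orbit of the vertex of $V$. This gives (2). If $V=\Lambda$ in Case 1, we have (1).

Finally let $V=\Lambda$ in Case 2, and suppose that $\Lambda$ is not small. Then $D\Lambda$ is not virtually polycyclic. It acts on the tree of the torus decomposition of $M$ with small edge stabilizers, and every subgroup $\Z^2$ is elliptic. So either (2) holds, or $\Lambda$ preserves a piece. If the piece is hyperbolic, Mostow rigidity gives (3), with the $P_i$ parabolic.

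If the piece is Seifert fibred, a power of the fibre lies in every $\bar P_i$ and generates a normal subgroup of $D\Lambda$. Then $M$ is Seifert fibred. By Nielsen realization, $D\Lambda$ maps with virtually cyclic kernel onto a cocompact discrete subgroup of $\Isom\HH^2$. The walls of the conjugates of the $\bar P_i$ do not cross, so their axes are disjoint or equal. We make their translation lengths small by pinching this invariant system of curves, and obtain (3).
\end{proof}

\section{Passage to the limit}\label{limit}

Let $(G,\cP)$ be as in Proposition \ref{atoroidal}. Then ${\rm cd}\,G=2$, and $G$ has no non--trivial virtually solvable normal subgroup. By Lemma \ref{vertex}, the holes of $G$ in $DG$ correspond to the cosets of the $P_i$. As the pair is atoroidal, no subgroup $\Z^2$ of $G$ separates $G$.

\begin{lemma}\label{csa}
Virtually solvable subgroups of $G$ and centralizers of non--trivial elements are abelian, and hence locally cyclic or $\Z^2$. The group $G$ does not split over an abelian subgroup relative to $\cP$.
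\end{lemma}

\begin{proof}
A solvable group of cohomological dimension at most $2$ is locally cyclic or a Baumslag--Solitar group ${\rm BS}(1,m)$ \cite{Gil}. For $|m|>1$ the latter contains no surface group, so Proposition \ref{pair} excludes it. A torsion free group which is virtually locally cyclic is locally cyclic. A subgroup which is virtually $\Z^2$ commensurates a conjugate of some $P_i$, and lies in it by Proposition \ref{pair}(4).

A non--abelian centralizer has free commutator subgroup \cite[Theorem 8.8]{Bie}. It is not solvable, so it contains $F_2\times\Z$, contradicting Lemma \ref{product}(1).

A non--trivial splitting over an abelian group $C$ relative to $\cP$ extends to $DG$. By Lemma \ref{functions} it gives a non--zero class in ${\rm H}_2(C;\Q)$, so $C\cong\Z^2$. Then $C$ separates $G$, which is impossible.
\end{proof}

\begin{lemma}\label{rips}
If $G$ acts isometrically on an $\mathbb R$--tree with abelian arc stabilizers, and each $P_i$ fixes a point, then $G$ fixes a point.
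\end{lemma}

\begin{proof}
Suppose not. As $G$ is finitely presented, we may replace the tree by a minimal geometric $G$--tree $T$ which admits a morphism to it, and in which the $P_i$ are elliptic. Arc stabilizers remain abelian. The tree $T$ is a graph of actions whose non--degenerate vertex trees are indecomposable or are arcs without branch points; see \cite[Section 1]{Gui} for both statements. Here a tree $Y$ with stabilizer $H$ is indecomposable if every arc of $Y$ is covered by a chain of $H$--translates of any given arc, with consecutive members overlapping in arcs. The orbits of $H$ are then dense in $Y$.

Suppose that $h\ne1$ fixes an arc of such a tree $Y$, and let $C$ be its centralizer. By Lemma \ref{csa}, non--trivial stabilizers of overlapping arcs lie in the same maximal abelian subgroup. So $H$ normalizes $C$. For $g\in H$ the group $\langle C,g\rangle$ is solvable, hence abelian, and so $H\le C$. If $C$ is locally cyclic, all its elements are elliptic. If $C\cong\Z^2$, it is elliptic or translates discretely along a line. In neither case can $Y$ be indecomposable.

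So the arcs in the indecomposable trees have trivial stabilizers, and $T$ is stable. It is not a line, as $G$ is not solvable. By \cite[Theorems 9.5 and 9.6]{BF}, $G$ splits relative to $\cP$ over a cyclic extension of a group which fixes an arc. This contradicts Lemma \ref{csa}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{atoroidal}]
Choose a descending chain of normal subgroups $G_k$ of finite index with trivial intersection, and let $\Lambda_k=G/R_k$ be the quotients of Section \ref{quot}. Fix a non--principal ultrafilter. As $R_k\le G_k$, the group $G$ embeds in the ultraproduct of the $\Lambda_k$. An ultraproduct of small groups is virtually solvable. Hence (2) or (3) of Proposition \ref{trichotomy} holds for almost all $k$. In case (3) the elements which act trivially for almost all $k$ form a virtually solvable normal subgroup, which is trivial. So $G$ embeds in the ultraproduct of the discrete groups, and almost all of these are non--elementary.

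Let $d_k$ be the infimum, over the points of the tree or of $\HH^3$, of the largest displacement by a member of a fixed finite generating set. Suppose that (3) holds and that the $d_k$ have finite limit. After conjugation the representations converge. By the theorem of J{\o}rgensen and Klein \cite{JK}, applied to the subgroup preserving orientation, the limit is discrete and almost all of the representations factor through it. So it is faithful, as required.

In the remaining cases we rescale by $d_k$, noting that $d_k\ge1$ for a simplicial tree. The limit is an $\mathbb R$--tree on which $G$ has no fixed point \cite{Pau}. The generators of $P_i$ have translation length zero, so $P_i$ fixes a point. Let $H$ fix an arc, and let the points $x_k$ converge to its midpoint. For trees, each commutator of elements of $H$ fixes a given edge at $x_k$ in the approximating segment, for almost all $k$. For $\HH^3$, it moves $x_k$ by less than the Margulis constant for almost all $k$, and the elements with this property generate an elementary discrete group. In both cases $[H,H]$ embeds in an ultraproduct of small groups. So $H$ is virtually solvable, and hence abelian. This contradicts Lemma \ref{rips}.
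\end{proof}

\section{Uniformization of the holes}\label{unif}

It remains to prove Theorem \ref{klein}. Let $A$ be as in that theorem. Write $S_j=\pi_1\Sigma_j$, where $\Sigma_j$ is a triangulated hyperbolic surface, oriented so that $z_j=c_j[\Sigma_j]$ with $c_j>0$. The Riemann surface
\[X=\coprod_jA\times_{S_j}\widetilde\Sigma_j\]
is a disjoint union of discs $X_U$, one for each hole $U$, and $A$ acts on it freely and cocompactly. Put $c_U=c_j$ for $U\in AU_j$. For $\lambda\subset\cH(A)$ let $X_\lambda$ be the union of the corresponding discs.

A function $f:A\to\C$ has \emph{finite energy} if $\delta f$ is square summable on a Cayley graph of $A$. Pull $f$ back along a fixed equivariant map from the vertices of $X$ to $A$, and interpolate linearly to get a function $\hat f$ on $X$. Let $\cA$ be the space of locally Lipschitz functions on $X$ which differ from such an $\hat f$ by an element of the Sobolev space $W^{1,2}(X)$. It is closed under composition with smooth Lipschitz maps $\C\to\C$. Let $\cL$ be the closure of $d\cA$ in the space of $L^2$ one--forms on $X$.

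\begin{lemma}\label{lagrange}
The pairing $\omega(\alpha,\beta)=\sum_Uc_U\int_{X_U}\alpha\wedge\beta$ vanishes on $\cL$. The map $\alpha\mapsto\alpha^{0,1}$ is an isomorphism from $\cL$ onto the space of $L^2$ forms of type $(0,1)$.
\end{lemma}

\begin{proof}
Functions $f,g$ of finite energy define classes in ${\rm H}^1(A;\ell^2A)$, and $\omega(d\hat f,d\hat g)$ is the value of their product in ${\rm H}^2(A;\C)$ on $\sum z_j=0$. As $X$ is complete, $dW^{1,2}(X)$ pairs trivially with closed $L^2$ forms. This proves the first statement.

The space $\cL$ is invariant under conjugation, and $\omega(\alpha,\bar\alpha)=0$ says that $\alpha^{1,0}$ and $\alpha^{0,1}$ have equal weighted norms. So the map is injective with closed range. The range contains $\bar\partial C_c^\infty(X)$, whose orthogonal complement is the space of antiholomorphic forms. By Proposition \ref{pair}(3) and the $L^2$ de Rham theorem \cite{Luck}, the harmonic forms in $\cL$ have half the von Neumann dimension of all harmonic forms. So their image is the whole space of antiholomorphic forms.
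\end{proof}

For $q\in X$ choose a local coordinate $\zeta$ centred at $q$, and let $\sigma_q$ be $1/\zeta$ times a cut--off function equal to $1$ near $q$. By Lemma \ref{lagrange} there is a unique meromorphic form $\eta_q\in d\sigma_q+\cL$. Up to a scalar it depends only on $q$.

\begin{proposition}\label{area}
There are a non--empty set $\lambda$ of holes and an injective holomorphic map $F:X_\lambda\to\widehat\C$, with image of full measure, having the following properties.
\begin{enumerate}
\item Restriction to $X_\lambda$, followed by extension by zero, preserves $\cL$. The forms so obtained are the pull--backs of the closed $L^2$ forms on $\widehat\C$.
\item For every $q\in X_\lambda$, the support of $\eta_q$ is $X_\lambda$. In particular, translates of $\lambda$ are equal or disjoint.
\item The stabilizer $A_0$ of $\lambda$ has a discrete faithful representation in ${\rm PSL}_2(\C)$ for which $F$ is equivariant. Its domain of discontinuity is $F(X_\lambda)$.
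\end{enumerate}
\end{proposition}

\begin{proof}
Choose a point $p$ in a disc of least weight $c_0$, and write $\eta_p=d\sigma_p+\alpha$. The form $\alpha$ is closed and smooth. Choose $g_n\in\cA$ with $dg_n\to\alpha$. After adding constants and functions of compact support, we may assume that all $g_n$ equal a fixed primitive of $\alpha$ near $p$. Put $F_n=\sigma_p+g_n$. We claim that
\begin{equation}\label{degree}
\sum_Uc_U\int_{X_U}F_n^*\theta=c_0\int_\C\theta
\end{equation}
for every smooth $2$--form $\theta$ with compact support in $\C$.

If $\int\theta=0$, then $\theta$ is a sum of forms $da\wedge db$ with $a,b\in C_c^\infty(\C)$. The functions $a\circ F_n$ and $b\circ F_n$ vanish near $p$ and belong to $\cA$, so the left side vanishes by Lemma \ref{lagrange}. Thus it is a constant multiple of $\int\theta$. To find the constant, translate $\theta$ towards infinity. A neighbourhood of the simple pole contributes $c_0\int\theta$. The rest tends to zero, since the Jacobian of $F_n$ is integrable there. This proves (\ref{degree}).

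By the Poincar\'e inequality, a subsequence of the $F_n$ converges almost everywhere on each disc, either to $\infty$ or to a primitive $F$ of $\eta_p$. Let $\lambda$ consist of the holes for which the limit is a non--constant primitive. The Jacobians converge in $L^1$ away from $p$, so we may pass to the limit in (\ref{degree}). For almost every $w$ we get
\[\sum_{U\in\lambda}c_U\cdot\#\{x\in X_U\mid F(x)=w\}=c_0.\]
As $c_0$ is the least weight, almost every point has exactly one preimage. An open map with this property is injective.

For $h\in C_c^\infty(\C)$ the forms $d(h\circ F_n)\in\cL$ converge to $F^*dh$ on $X_\lambda$ and to zero elsewhere, by dominated convergence. The forms $dh$ are dense among the closed $L^2$ forms on $\widehat\C$, and $F^*$ is an isometry. So $\cL$ contains the space $\cL_\lambda$ of pull--backs of closed $L^2$ forms. Every $L^2$ form of type $(0,1)$ on $\widehat\C$ is the $(0,1)$--part of a closed one. Given $\beta\in\cL$, we may thus choose $\beta'\in\cL_\lambda$ such that $\beta-\beta'$ has type $(1,0)$ on $X_\lambda$. Being $\omega$--orthogonal to $\cL_\lambda$, this difference vanishes on $X_\lambda$. This proves (1).

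By (1) and uniqueness, for $q\in X_\lambda$ the form $\eta_q$ vanishes off $X_\lambda$. On $X_\lambda$ it is given, up to sign, by the kernel
\[\frac{dF(x)\,dF(q)}{(F(x)-F(q))^2}.\]
This proves (2), and shows that $F$ and $F\circ a$ have the same kernel for $a\in A_0$. Fixing $q$ and integrating, we see that $F\circ a=M_U\circ F$ on each disc, with $M_U$ a M\"obius transformation. After composing with a M\"obius transformation, assume that $M_U$ is the identity on the disc of $q$. Then $M_U'(w)/(M_Uw-v)^2=1/(w-v)^2$ for all $U$ and an open set of values $v$, so every $M_U$ is the identity. Hence $M_U$ does not depend on $U$, and we obtain the representation.

The action on the dense open set $F(X_\lambda)$ is free and properly discontinuous, and it is cocompact by (2). So the representation is discrete and faithful, and $F(X_\lambda)$ is open, closed and dense in the domain of discontinuity.
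\end{proof}

\section{Convex cocompactness}\label{cc}

We identify $X_\lambda$ with its image and regard $A_0$ as a Kleinian group. The limit set of a subgroup $B$ is denoted by $\Lim B$. We shall use that $\cL$ is defined by equations over the group ring. The first step is to descend these equations to $A_0$.

\begin{lemma}\label{descent}
For every subgroup $B$ of a locally indicable group $A$ we have $\cD(A)\cap\cU(B)=\cD(B)$.
\end{lemma}

\begin{proof}
We use the induction of Dicks, Herbera and S\'anchez \cite{DHS}, as in \cite[Section 4]{JL}. The elements of $\cD(A)$ have a complexity in a well ordered set, which is unchanged by multiplication with group elements. If $x$ is not a scalar multiple of a group element, there are $g\in A$, a finitely generated subgroup $H$ with $xg\in\cD(H)$, and an epimorphism $\varphi:H\to\Z$ for which all components of $xg$ have lower complexity than $x$.

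Suppose that such an $x$ lies in $\cU(B)$. The bounded operator $(1+xx^*)^{-1/2}x$ is non--zero, and its Fourier coefficients are supported in $B\cap Hg^{-1}$. So, after multiplying $x$ by an element of $B$, we may assume that $g=1$. Then $x\in\cU(H_0)$, where $H_0=H\cap B$.

In the locally indicable double $H*_{H_0}H'$ the two copies of $x$ coincide, and $\varphi$ extends. So the two copies of each component coincide, and they lie in $\cU(H)\cap\cU(H')=\cU(H_0)$. By induction the components lie in $\cD(H_0)$. If $\varphi(H_0)=0$, only one component is non--zero and we are done. Otherwise $x$ is a Laurent series over $\cD(H_0\cap\ker\varphi)$ in an element of $H_0$. Being rational, its coefficients eventually satisfy a linear recurrence over $\cD(\ker\varphi)$. Linear dependence descends to a division subring, so they satisfy a recurrence over $\cD(H_0\cap\ker\varphi)$. Hence $x\in\cD(H_0)$.
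\end{proof}

Let $J$ index the orbits of holes which meet $\lambda$, and choose $U_j\in\lambda$ for $j\in J$. Lift the edges of $\Sigma_j$ to $X_{U_j}$. This identifies the square summable simplicial $1$--cochains on $X_\lambda$ with $\ell^2(A_0)^n$. Linear interpolation turns a cocycle $z$ into a closed $L^2$ form $w(z)$. Let $Z\subset\ell^2(A_0)^n$ be the space of cocycles with $w(z)\in\cL$.

\begin{lemma}\label{rational}
The group $A_0$ is finitely generated, and there are matrices $\Phi$ and $\Psi$ over $\Q A_0$ such that $Z$ is the closure of $\Psi(\ker\Phi)$, the kernel being taken in $\ell^2$.
\end{lemma}

\begin{proof}
Let $Z^+\subset\ell^2(A)^n$ be the analogous space for the union of all translates of $X_\lambda$. It is the closed span of the coboundaries and the restrictions of the $\ell^2$ cocycles of $A$. As $A$ is of type ${\rm FP}$, these cocycles form the kernel of a matrix over $\Q A$. By row reduction over $\cD(A)$, the space $Z^+$ is the graph of a matrix $\Xi$ over $\cD(A)$, after a permutation of coordinates.

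By Proposition \ref{area}, $Z^+$ is induced from $Z$. So the orthogonal projection onto $Z^+$ has blocks $p_{ik}$ over $\mathcal N(A_0)$, and $\Xi=p_{21}p_{11}^{-1}$ is a matrix over $\cU(A_0)$. By Lemma \ref{descent} it is a matrix over $\cD(A_0)$. Thus $\Xi=PQ^{-1}R$ for matrices $P,Q,R$ over $\Q A_0$, and $Z$ is the closure of $\{(x,Py)\mid Qy=Rx\}$.

These matrices are defined over a finitely generated subgroup $A_1\le A_0$ containing the $S_j$ with $j\in J$. So restriction to the discs of $\bigcup_{j\in J}A_1U_j$ preserves $Z$, and hence $\cL$. For $q$ in these discs, $\eta_q$ is then supported on them. By Proposition \ref{area}(2) we get $A_0U_j=A_1U_j$, so $A_0=A_1$.
\end{proof}

\begin{lemma}\label{cut}
Let $B\le A_0$, and let $E\subset A_0$ be a left $B$--invariant set whose frontier $\partial E$ is $B$--bounded. Let $a_k\in E$ and $a_k'\notin E$ be sequences whose distances from $\partial E$ tend to infinity. If $a_ko$ and $a_k'o$ converge to the same point $x\in\Lim A_0$, for some $o\in X_\lambda$, then $x\in\Lim B$.
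\end{lemma}

\begin{proof}
Consider the vectors in $\ker\Phi$ which vanish on a sufficiently large neighbourhood of $\partial E$. They form a subspace of finite codimension $d$ over $\mathcal N(B)$, and multiplication by $1_E$ keeps them in $\ker\Phi$ and commutes with $\Psi$ on them. So there is a closed $B$--invariant subspace $Z'\subset Z$, of codimension at most $d$, with $1_EZ'\subset Z$.

Call a triangle of $X_\lambda$ positive if all edges which meet it have their coordinates in $E$, negative if they have their coordinates in $E^c$, and mixed otherwise. The mixed triangles form finitely many $B$--orbits. Let $\chi$ be the indicator function of the union of the positive triangles.

Suppose that $x\notin\Lim B$. A small round disc $O$ about $x$ is then disjoint from its $B$--translates and from the mixed triangles. It contains both positive and negative triangles. So $\chi$ is not almost everywhere constant on $O$, and the distribution $d\chi$ has infinite support in $O$. Choose an integer $N>d$ and functions $h_1,\dots,h_N\in C_c^\infty(O)$, with disjoint supports, such that no form $\chi\,dh_i$ is closed.

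The restriction of $h_i$ to the vertices has square summable coboundary $\delta h_i$, and $h_i$ differs from its linear interpolation by an element of $W^{1,2}(X)$. This follows from Koebe's distortion theorem and the finiteness of the spherical area. Both functions vanish on mixed triangles. Hence $\delta h_i\in Z$, and $w(1_E\delta h_i)\equiv\chi\,dh_i$ modulo $\cL$.

For $\xi\in\ell^2(B)^N$ put $h_\xi=\sum\xi_{b,i}\,h_i\circ b^{-1}$. As the supports are disjoint, $\xi\mapsto dh_\xi$ and $\xi\mapsto\delta h_\xi\in Z$ are bounded and $B$--equivariant. So the congruence holds for $h_\xi$. Since $N>d$, there is a $\xi\ne0$ with $\delta h_\xi\in Z'$. Then $\chi\,dh_\xi\in\cL$, so this form is closed on $\widehat\C$ by Proposition \ref{area}(1). This contradicts the choice of the $h_i$.
\end{proof}

\begin{proposition}\label{cocompact}
The Kleinian group $A_0$ is convex cocompact.
\end{proposition}

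\begin{proof}
It is finitely generated and torsion free and does not contain $\Z^2$. By the theorems of Scott \cite{Scott}, Thurston and Brooks \cite{Bro}, it is abstractly isomorphic to a quasiconvex subgroup of a cocompact lattice $\Pi\le{\rm PSL}_2(\C)$. In particular it is hyperbolic, with Gromov boundary $\partial A_0\subset\partial\Pi$.

Let sequences $a_k$ and $a_k'$ converge to distinct points of $\partial A_0$. By Kahn and Markovic \cite{KM}, see \cite{BW}, each round circle in $\partial\Pi$ is a limit of limit circles of quasi--Fuchsian surface subgroups of $\Pi$. So there are two such subgroups with disjoint limit circles, each of which separates the two points. Their intersections $B$ and $B'$ with $A_0$ are finitely generated, and $B\cap B'=1$. The sides of the two surfaces define subsets of $A_0$ as in Lemma \ref{cut}.

If $a_ko$ and $a_k'o$ had a common limit, it would therefore lie in $\Lim B\cap\Lim B'$. Anderson's theorem \cite{And} applies to finitely generated subgroups of a Kleinian group with non--empty domain of discontinuity. It says that this intersection consists of $\Lim(B\cap B')$ and fixed points of parabolic subgroups of rank two. In our case it is empty.

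It follows that $\lim a_ko\mapsto\lim a_k$ defines a continuous equivariant surjection $\pi:\Lim A_0\to\partial A_0$. Let $x\in\Lim A_0$. The point $\pi(x)$ is conical, so there are distinct $a_k$ and points $\beta\ne\beta'$ with $a_k\pi(x)\to\beta'$ and $a_k\zeta\to\beta$ for all $\zeta\ne\pi(x)$. Pass to a subsequence having an attracting point $y$ in $\widehat\C$. Then $\pi(y)=\beta$, so the points $a_kx$ stay away from $y$. Thus $x$ is a conical limit point. A Kleinian group all of whose limit points are conical is convex cocompact \cite{BM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{klein}]
By Propositions \ref{area} and \ref{cocompact}, $N=(\HH^3\cup X_\lambda)/A_0$ is a compact aspherical $3$--manifold whose boundary consists of the $\Sigma_j$ with $j\in J$. These surfaces all have weight $c_0$, so $\sum_{j\in J}z_j=0$ in ${\rm H}_2(A_0;\Q)$. This class is represented by the indicator function of the union of the holes in $\lambda$. By Lemma \ref{functions} that function is constant outside an $A$--bounded set. Hence $\lambda$ contains every hole and $A_0=A$. So $N$ realizes $(A,\{S_j\})$.
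\end{proof}

\end{document}
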